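\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\title[The convexity exponent and the distortion of trees]{Metrical characterization of the convexity exponent and distortion of trees in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q_X$ be the infimum of the power types of the moduli of convexity of the equivalent norms on an infinite dimensional Banach space $X$. We prove that $q_X\ge q$ if and only if the infinite binary tree, with an explicit metric depending only on $q$, embeds into $X$. For $q=\infty$ this is the Bourgain--Baudier characterization of super-reflexivity. We also prove that every finite weighted tree embeds into $X$ as well as it does into $\ell_{q_X}$, up to a constant, although $\ell_{q_X}$ need not be finitely representable in $X$. Consequently the distortion of any finite tree in $X$ is its Euclidean distortion to the power $2/q_X+o(1)$, and the exponent in Bourgain's lower bound is sharp in every infinite dimensional Banach space.
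\end{abstract}

\maketitle

\section{Introduction and Notation}

Throughout, $X$ is a real infinite dimensional Banach space with closed unit ball $B_X$. An \emph{embedding} is a bi-Lipschitz map $f$, and its \emph{distortion} is $\|f\|_{Lip}\|f^{-1}\|_{Lip}$. We write $c_X(M)$ for the infimum of the distortions of the embeddings of a metric space $M$ into $X$.

In a rooted tree, $s\le t$ means that $s$ is an ancestor of $t$, possibly equal to $t$, and $s\wedge t$ is the last common ancestor. A \emph{weighted tree} has positive edge lengths and is viewed as its vertex set with the path metric. Let $T$ be the infinite binary tree, $\rho$ its graph metric, $|t|$ the distance from $t$ to the root, and $T_n=\{t\in T: |t|\le n\}$.

A norm is \emph{$r$-convex} if its modulus of convexity is at least $c\e^r$ for some $c>0$. The \emph{convexity exponent} of $X$ is
$$q_X=\inf\{r\ge2:\ X\text{ has an equivalent $r$-convex norm}\}.$$
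By Pisier's theorem \cite{P1}, $q_X<\infty$ exactly when $X$ is super-reflexive.

Bourgain \cite{B} proved that $q_X=\infty$ if and only if $\sup_n c_X(T_n)<\infty$. Baudier \cite{Ba} showed that this holds if and only if $(T,\rho)$ embeds into $X$. Many other metric characterizations of super-reflexivity are now known: see \cite{JS,O}, the recent characterization by Markov type \cite{OA}, and \cite{BLP} for ordinal indices. One half of Bourgain's theorem is quantitative (see also \cite{Ma,LNP,Kl}). If $X$ has an equivalent $r$-convex norm, then
\begin{equation}\label{lower}
c_X(T_n)\ge c(\log n)^{1/r}.
\end{equation}
This is sharp in $\ell_r$. Matou\v sek \cite{Ma} considered the problem of the distortion of general trees in a given Banach space, and found the worst case in $\ell_r$. Lee, Naor and Peres \cite{LNP} computed the $\ell_r$-distortion of each individual tree, up to constants.

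The Maurey--Pisier theorem \cite{MP} transfers these embeddings to $X$ when $r$ is the infimum of the cotypes of $X$. But that number can be strictly smaller than $q_X$, even if $X$ is super-reflexive \cite[Chapter 12]{P2}, and then the upper and lower bounds have different exponents. Mendel and Naor \cite{MN}, completing \cite{LNP}, characterized the spaces with an equivalent $r$-convex norm by a metric inequality, Markov $r$-convexity. Its failure provides a configuration which depends on $X$, with estimates that hold on average. It does not provide an embedding of a prescribed metric space.

We close this gap. For $2\le q\le\infty$, give to the edges of $T$ between the levels $j-1$ and $j$ the length
$$w_j=(\log_2 2j)^{-1/q}.$$
Let $\rho_q$ be the resulting path metric, and set
$$\sigma_q(s,t)=\big||s|-|t|\big|+\rho_q(s,t).$$
This is a horizontally contracted tree, of the kind introduced in \cite{MN}. The metric $\sigma_\infty$ is equivalent to $\rho$. Our main result is the following.

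\begin{thm}\label{main}
Let $2\le q\le\infty$. The following assertions are equivalent.
\begin{enumerate}[i)]
\item $q_X\ge q$.
\item $(T,\sigma_q)$ embeds into $X$.
\item There is $C$ such that $c_X(S)\le C\,c_{\ell_q}(S)$ for every finite weighted tree $S$.
\item There is $C$ such that $c_X(T_n)\le C(\log n)^{1/q}$ for every $n\ge2$.
\end{enumerate}
\end{thm}

Assertion $iii)$ is a Maurey--Pisier theorem for trees. It leads to the formula
$$c_X(S)=c_{\ell_2}(S)^{2/q_X+o(1)}\qquad\text{as }c_{\ell_2}(S)\to\infty,$$
uniformly over all finite weighted trees $S$ (Corollary \ref{law}).

We use two classical theorems. Call a martingale $(M_k)$ on a finite probability space \emph{admissible} if $M_0=0$ and $\|M_k-M_{k-1}\|\le1$ pointwise for all $k$. The first statement is \cite[Lemma 3.1 and Theorem 3.1]{P1}, combined with the duality between smoothness and convexity. The second is from \cite{J}.

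\begin{thm}[Pisier]\label{pisier}
Let $1<p<2$. Suppose that there is $C$ such that $(\E\|M_m\|^2)^{1/2}\le Cm^{1/p}$ for all $m$ and all admissible martingales in $X^*$. Then $q_X\le p/(p-1)$.
\end{thm}

\begin{thm}[James]\label{james}
Let $Z$ be super-reflexive. There are $\kappa>1$ and $A$ such that every finite basic sequence $(z_i)$ in $Z$ with basis constant at most $2$ satisfies $\|\sum z_i\|\le A(\sum\|z_i\|^\kappa)^{1/\kappa}$.
\end{thm}

Fix a free ultrafilter $\U$ on $\N$. The ultrapower $X_\U$ is finitely representable in $X$. If $X$ is super-reflexive, then so is $X_\U$, and its dual is $(X^*)_\U$ (see \cite{H}).

\section{Weak trees in the ultrapower}

If $q_X$ is large, then $B_X$ contains martingales with many large increments. Such a martingale may have only two directions available at each step, whereas the embedding of a tree must keep a very large number of branches apart. We show that in $X_\U$ infinitely many directions are available at each step, with no loss in the exponent. A related principle is Lancien's comparison between the dentability index of $X$ and the Szlenk index of $L_2(X)$ \cite{La}. We cannot use $L_2(X)$, since we must stay finitely representable in $X$.

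A \emph{weak tree of height $m$} in a Banach space $Z$ is a nonempty set of sequences $(x_0,\dots,x_m)$ in $Z$, called \emph{branches}, with a common first term and the following property. If $(x_0,\dots,x_k)$ is an initial segment of a branch and $k<m$, then $x_k$ lies in the weak closure of
$$\{x:\ (x_0,\dots,x_k,x)\text{ is an initial segment of a branch}\}.$$
Two operations will be needed.
\begin{enumerate}[(W1)]
\item If the branches are colored with finitely many colors, then some color class contains a weak tree of height $m$.
\item Let $k_0<\dots<k_l\le m$ and fix an initial segment $(x_0,\dots,x_{k_0})$. The sequences $(x_{k_0},\dots,x_{k_l})$ obtained from the branches extending it form a weak tree.
\end{enumerate}
For (W1), assign to each initial segment $(x_0,\dots,x_{m-1})$ a color such that $x_{m-1}$ is in the weak closure of the endpoints of its extensions of that color, and use induction on $m$. Property (W2) holds because taking the weak closure twice adds no points.

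\begin{thm}\label{linear}
Let $X$ be super-reflexive, $2\le q\le q_X$ and $m\ge1$. There are $a_1,\dots,a_m\in\{1,2,4,\dots\}$ with $\sum a_k\le40m$, and a weak tree of height $m$ in $X_\U$ whose branches satisfy
$$x_0=0,\qquad \|x_k\|\le16m^{1/q},\qquad a_k\le\|x_k-x_{k-1}\|\le2a_k\qquad(1\le k\le m).$$
\end{thm}

We first produce weak trees with long branches. The construction takes place in the dual. There a martingale can grow faster than $\sqrt m$, while its scalar projections cannot.

\begin{lem}\label{long}
Let $X$ be super-reflexive, $2<r<q_X$ and $n\ge2$. The unit ball of $X_\U$ contains a weak tree of height $n$ whose branches satisfy
$$\sum_{k=1}^n\|x_k-x_{k-1}\|\ge\frac{n^{1-1/r}-2}{C_0\log n},$$
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
Let $1/p=1-1/r$, so that $1<p<2$. Let $\tau(m)$ be the supremum of $\E\|M_m\|$ over the admissible martingales in $X^*$. The function $\tau$ is nondecreasing and subadditive, and $\tau(1)=1$.

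\smallskip
\noindent\emph{Step 1: choice of the lengths.} By Doob's inequality, the probability that $\|M_k\|\ge2\tau(m)$ for some $k\le m$ is at most $1/2$. Apply this conditionally at the successive times at which the martingale has moved by at least $2\tau(m)$ since the preceding such time. Each of these moves has norm at most $2\tau(m)+1\le 3\tau(m)$. Hence
\begin{equation}\label{tail}
\PP\big(\|M_m\|\ge3j\,\tau(m)\big)\le2^{-j}\qquad(j\ge1).
\end{equation}
In particular $(\E\|M_m\|^2)^{1/2}=O(\tau(m))$. Since $r<q_X$, Theorem \ref{pisier} shows that $\tau(m)/m^{1/p}$ is unbounded. By monotonicity of $\tau$, the sequence $\theta_j=\tau(n^j)/n^{j/p}$ is unbounded too. So $\theta_{j+1}\ge\max(\theta_j,1)$ for infinitely many $j$. Enumerate the corresponding integers $n^j$ as $(m_i)$. As $\tau(m_i)\ge\tau(nm_i)/n\ge m_i^{1/p}/n$, we have
\begin{equation}\label{lengths}
\tau(nm_i)\ge n^{1/p}\tau(m_i)\qquad\text{and}\qquad \lim_i\frac{m_i}{\tau(m_i)^2}=0.
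\end{equation}

\smallskip
\noindent\emph{Step 2: a weak tree in the dual.} For $y\in X^*$ and $0\le j\le n$, put
$$V^i_j(y)=\sup\E\Big\|y+\frac{M_{jm_i}}{\tau(m_i)}\Big\|,$$
where the supremum is over admissible martingales. These functions are $1$-Lipschitz and nondecreasing in $j$. Also $V_0^i(y)=\|y\|$ and $V_n^i(0)\ge n^{1/p}$.

Fix $i$, $y$ and $j<n$. Conditioning a nearly optimal martingale on its first $m_i$ steps, we find a random vector $\xi=M_{m_i}/\tau(m_i)$ such that
$$\Theta=V^i_j(y+\xi)-V^i_{j+1}(y)$$
has expectation at least $-1/(4n)$. Note that $\Theta\le\|\xi\|$. By \eqref{tail}, if $C_0$ is large enough, then $L=C_0\log n\ge 1$ satisfies $\E[\|\xi\|\mathbf 1_{\|\xi\|>L}]\le1/(8n)$. Let $G$ be the event $\{\|\xi\|\le L,\ \Theta\ge-1/n\}$. Then
$$-\frac1{4n}\le\E\Theta\le L\,\PP(G)+\frac1{8n}-\frac1n\Big(\frac78-\PP(G)\Big),$$
so $\PP(G)\ge1/(2n(L+1))$. This bound does not depend on $i$ or $y$. On the other hand, scalar martingale differences are orthogonal, so
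$$\E|\langle\xi,x\rangle|^2\le\frac{m_i}{\tau(m_i)^2}\,\|x\|^2\qquad(x\in X).$$
Let $l\ge1$ and $\eta>0$. By \eqref{lengths} and Chebyshev's inequality, the following holds for all large $i$, uniformly in $y$: given any $l$ vectors of $B_X$, there is an outcome in $G$ for which $\xi$ is at most $\eta$ in absolute value on each of them.

Let $Z=X_\U$, and define $V_j$ on $Z^*=(X^*)_\U$ by $V_j((y_i))=\lim_\U V_j^i(y_i)$. The weak topology of $Z^*$ is given by $Z$. So we have proved that, for every $y\in Z^*$, the origin is in the weak closure of
$$\{\xi\in Z^*:\ \|\xi\|\le L,\ V_j(y+\xi)\ge V_{j+1}(y)-1/n\}.$$
Using this for $j=n-1,\dots,0$, we obtain a weak tree in $Z^*$ whose branches satisfy
$$y_0=0,\qquad\|y_k-y_{k-1}\|\le L,\qquad\|y_n\|\ge n^{1/p}-1.$$

\smallskip
\noindent\emph{Step 3: duality.} This step is a standard argument from the theory of the Szlenk index (compare \cite{GKL}). For each initial segment $u=(y_0,\dots,y_{k-1})$, $k\le n$, choose an ultrafilter on its one-step extensions along which $y_k\to y_{k-1}$ weakly. To each branch attach $x_n\in B_Z$ with $\langle y_n,x_n\rangle=\|y_n\|$. Going backwards, attach to $u$ the weak limit $x_{k-1}\in B_Z$ of the vectors $x_k$ attached to its extensions. We have
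\begin{align*}
\langle y_k,x_k\rangle-\langle y_{k-1},x_{k-1}\rangle
={}&\langle y_k-y_{k-1},x_k-x_{k-1}\rangle\\
&+\langle y_k-y_{k-1},x_{k-1}\rangle+\langle y_{k-1},x_k-x_{k-1}\rangle .
\end{align*}
The last line tends to $0$ along the ultrafilter. Starting from the root, keep only the extensions for which it is at most $1/n$. They form a member of the ultrafilter, so the sequences $(x_0,\dots,x_n)$ attached to the remaining branches form a weak tree. Summing over $k$ gives
$$n^{1/p}-1\le\langle y_n,x_n\rangle\le L\sum_{k=1}^n\|x_k-x_{k-1}\|+1.\qedhere$$
\end{proof}

The losses in Lemma \ref{long} are removed by a blocking argument, in the spirit of \cite{MP}.

\begin{lem}\label{block}
Let $r\ge2$, and let $x_0,\dots,x_n$ be points of the unit ball of a normed space with $\sum\|x_k-x_{k-1}\|\ge16m\,n^{1-1/r}$. There are $\lambda\in 2^{\Z}\cap[1/n,2]$ and $k_0<\dots<k_m$ such that, for $1\le j\le m$,
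$$\|x_{k_j}-x_{k_{j-1}}\|\ge\lambda,\qquad \|x_{k_j}-x_{k_0}\|\le8m^{1/r}\lambda,\qquad\sum_{i=1}^m\|x_{k_i}-x_{k_{i-1}}\|\le40m\lambda.$$
\end{lem}

\begin{proof}
For $\lambda\in2^\Z$, let $N(\lambda)$ be the largest number of steps of a subsequence whose consecutive terms are at distance at least $\lambda$. We use the following observation.
\begin{itemize}
\item[($*$)] If $i_1<j_1\le i_2<j_2\le\dots\le i_N<j_N$ and $\|x_{j_l}-x_{i_l}\|\ge2\lambda$ for all $l$, then $N(\lambda)\ge N$.
\end{itemize}
Indeed, start from $x_0$. At stage $l$, one of $x_{i_l},x_{j_l}$ is at distance at least $\lambda$ from the last point chosen, and we choose it.

Since $N(\lambda)\le n$, and $N(\lambda)=0$ for $\lambda>2$, the quantity $\lambda^rN(\lambda)$ has a maximum $K$ on $2^\Z$. By ($*$), the $j$-th largest of the numbers $\|x_k-x_{k-1}\|$ is at most $4(K/j)^{1/r}$. Their sum is thus at most $8K^{1/r}n^{1-1/r}$, which gives $K\ge(2m)^r$. Fix $\lambda$ attaining the maximum and put $N=N(\lambda)$. Then $1/n\le\lambda\le2$, $N\ge m$, and
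\begin{equation}\label{max}
N(\mu\lambda)\le\mu^{-r}N\qquad(\mu=1,2,4,\dots).
\end{equation}

Take a subsequence realizing $N(\lambda)$. By ($*$) and \eqref{max}, at most $\mu^{-2}N$ of its steps have length in $[2\mu\lambda,4\mu\lambda)$. Its total length is therefore at most $2\lambda N+\sum_\mu4\lambda N/\mu=10\lambda N$. Divide its first $Wm$ steps into $W=\lfloor N/m\rfloor\ge N/(2m)$ groups of $m$ consecutive steps. Fewer than $W/2$ groups have length greater than $40m\lambda$.

Let $\mu$ be the least power of $2$ with $\mu^r\ge4m$, so that $\mu\le4m^{1/r}$. By ($*$) and \eqref{max}, at most $N/(4m)\le W/2$ groups contain a point at distance at least $2\mu\lambda$ from their first point. Some group has neither defect, and it gives the required indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By Dvoretzky's theorem \cite{Dv}, $X_\U$ contains $\ell_2$ isometrically. So for $q=2$ we can take $x_k=e_{i_1}+\dots+e_{i_k}$, where $i_1<\dots<i_m$ and $(e_i)$ is orthonormal.

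Let $q>2$. Choose $2<r<r'<q$ with $m^{1/r}\le2m^{1/q}$. For large $n$, Lemma \ref{long} with exponent $r'$ gives a weak tree all of whose branches satisfy the hypothesis of Lemma \ref{block} with exponent $r$. Color each branch by the resulting $\lambda$ and $k_0,\dots,k_m$, together with the powers of two $a_j$ defined by
$$a_j\le\lambda^{-1}\|x_{k_j}-x_{k_{j-1}}\|<2a_j.$$
There are finitely many colors. Apply (W1) and then (W2), translate the first term to $0$, and divide by $\lambda$.
\end{proof}

\section{Metrical characterization of the convexity exponent}

We embed a tree by integrating a velocity along its branches. The velocity is built from endpoints of branches of weak trees, and each level of a weak tree separates the pairs of points at one dyadic scale. Bounded weak trees were used to embed trees by Baudier, Kalton and Lancien \cite{BKL}, under the assumption that the dual space has Szlenk index greater than $\omega$.

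Here there is a further obstruction. Two points at the same height must stay much closer than the size of the velocity would suggest, and some steps $a_k$ may be large. We therefore use a large step only for a short time. During the rest of the time we change it so often that its effect averages out.

A \emph{height} on a finite rooted tree is a real function $H$ on the vertices which vanishes at the root and satisfies $H(s)\le H(t)$ whenever $s\le t$.

\begin{prop}\label{finite}
Let $X$ be super-reflexive and $2\le q\le q_X$. There is $C$ with the following property. Let $Y$ be a closed subspace of finite codimension in $X$, let $S$ be a finite rooted tree with a height $H$, and let $U\subset\Z$ be finite. Then there is $g:S\to Y$, vanishing at the root, such that for all $s,t\in S$:
\begin{enumerate}[a)]
\item if $s\le t$, then $\|g(s)-g(t)\|\le C|U|^{1/q}\,(H(t)-H(s))$;
\item if $H(s)=H(t)$, then $\|g(s)-g(t)\|\le C\,(H(t)-H(s\wedge t))$;
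\item if $j\in U$ and $H(t)-H(s\wedge t)\ge3\cdot2^j$, then $\|g(s)-g(t)\|\ge2^j$.
\end{enumerate}
\end{prop}

\begin{proof}
By finite representability and rescaling, it is enough to construct $g$ in $Y_\U$, with $2^j/4$ as the lower bound in $c)$. Since $q_Y=q_X$, Theorem \ref{linear} applies to $Y$. Let $\kappa$ and $A$ be given by Theorem \ref{james} for $X_\U\supset Y_\U$, and fix an integer $\nu\ge\kappa/(\kappa-1)$. All constants will depend only on $q$, $\kappa$, $\nu$ and $A$.

\smallskip
\noindent\emph{Step 1: distribution of the scales.} A \emph{chain} is a sequence $j_1>\dots>j_m$ in $U$, together with a weak tree of height $m$ as in Theorem \ref{linear}, such that
\begin{equation}\label{chain}
2^{j_{k+1}}\le2^{j_k}/a_k^\nu\qquad(1\le k<m).
\end{equation}
Every nonempty $U'\subset U$ contains a chain of length
$$m=\max\big(1,\lfloor|U'|/(40\nu)\rfloor\big)\ge|U'|/(80\nu).$$
This is clear if $m=1$. Otherwise, list $U'$ in decreasing order, start with its first element, and advance by $1+\nu\log_2a_k$ places to go from $j_k$ to $j_{k+1}$. There is enough room, because $\sum_{k\le m}(1+\nu\log_2a_k)\le\nu\sum a_k\le|U'|$.

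Removing such chains one after the other, we partition $U$. The size of the remainder decreases geometrically, so the lengths $m_1,m_2,\dots$ of the chains satisfy
\begin{equation}\label{sum}
\sum_i m_i^{1/q}\le C_1|U|^{1/q}.
\end{equation}
If $j$ is the $k$-th term of its chain, write $a(j)$ for the corresponding $a_k$.

\smallskip
\noindent\emph{Step 2: definition of $g$.} For $j\in U$, a \emph{$j$-block} is an interval $(\beta,\beta+2^j]$, where $\beta\ge0$ is a multiple of $2^j$. Cut each $j$-block into half-open \emph{$j$-pieces}: a first piece of length $2^j/a(j)$, followed by pieces of length $2^j/a(j)^\nu$. All these lengths are powers of $2$. So by \eqref{chain}, if $j'$ precedes $j$ in a chain, then every $j$-block is contained in a $j'$-piece.

For $t\in S$ and a real number $u\le H(t)$, let $t[u]$ be the first ancestor of $t$ with height at least $u$. Thus
\begin{equation}\label{label}
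t[u]=v[u]\qquad\text{if }v\le t\text{ and }u\le H(v).
\end{equation}
For $0<u\le H(t)$ and $j\in U$, define the \emph{state}
$$\alpha_j(t,u)=\big(j,\ I,\ t[\beta-2^j]\big),$$
where $I$ is the $j$-piece and $(\beta,\beta+2^j]$ the $j$-block containing $u$. There are finitely many states. If $j'$ immediately precedes $j$ in a chain, then $\alpha_j(t,u)$ determines $\alpha_{j'}(t,u)$. This follows from the nesting of the pieces and from \eqref{label}, since $\beta'-2^{j'}\le\beta-2^j$. We call $\alpha_{j'}(t,u)$ the parent of $\alpha_j(t,u)$.

Enumerate the states so that parents come before their children. In this order, we choose vectors $z_\alpha\in Y_\U$ subject to the following requirement. If $\alpha_1,\dots,\alpha_k=\alpha$ is the full list of ancestors of $\alpha$, then
$$(0,\ z_{\alpha_1},\ z_{\alpha_1}+z_{\alpha_2},\ \dots,\ z_{\alpha_1}+\dots+z_{\alpha_k})$$
is an initial segment in the weak tree of the relevant chain. At each stage the possible choices have norm at least $1$, and $0$ lies in their weak closure. By Mazur's selection argument, we can make the whole sequence $(z_\alpha)$ basic with constant at most $2$. If $\alpha$ has first coordinate $j$, then $a(j)\le\|z_\alpha\|\le2a(j)$. Set
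$$g(t)=\sum_{j\in U}\int_0^{H(t)}z_{\alpha_j(t,u)}\,du.$$

\smallskip
\noindent\emph{Step 3: the estimates.} Fix $s,t$, and write $h=H(s\wedge t)$ and $D=H(t)-h$. By \eqref{label}, $\alpha_j(s,u)=\alpha_j(t,u)$ for $u\le h$.

\smallskip
$a)$ The sum of the $z_{\alpha_j(t,u)}$, as $j$ runs over the $i$-th chain, is the endpoint of a branch. So it has norm at most $16m_i^{1/q}$. Integrate over $(H(s),H(t)]$ and use \eqref{sum}.

\smallskip
$b)$ If $2^j\ge D$, then $\beta-2^j\le h$ for every $j$-block meeting $(0,H(t)]$. So the terms of index $j$ in $g(s)$ and $g(t)$ are equal. If $2^j<D$, then $(h,h+D]$ meets at most $3D/2^j$ of the $j$-blocks. For the pieces $I$ of one block we have, with $a=a(j)$,
$$\sum_I(2a|I|)^\kappa\le2^{(j+1)\kappa}\big(1+a^{\kappa-\nu(\kappa-1)}\big)\le2\cdot2^{(j+1)\kappa}.$$
Different pieces carry different terms of the basic sequence. Hence Theorem \ref{james} gives
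$$\Big\|\int_h^{h+D}z_{\alpha_j(t,u)}\,du\Big\|\le A\,2^{j+1}\Big(\frac{6D}{2^j}\Big)^{1/\kappa},$$
and the same holds for $s$. Since $\kappa>1$, the sum of these bounds over all $j$ with $2^j<D$ is at most $C_2D$.

\smallskip
$c)$ There is a $j$-block $(\beta,\beta+2^j]$ with $\beta-2^j>h$ and $\beta+2^j\le H(t)$. Let $I$ be its first piece and $\alpha=(j,I,t[\beta-2^j])$. The coefficient of $z_\alpha$ in $g(t)$ is $2^j/a(j)$. Its coefficient in $g(s)$ is $0$, because $t[\beta-2^j]$ has height greater than $h$ and so is not an ancestor of $s$. The coordinate projections of $(z_\alpha)$ have norm at most $4$. Hence $\|g(s)-g(t)\|\ge2^j/4$.
\end{proof}

To combine several maps we use Mazur's lemma in the following form. If finite dimensional subspaces $F_n$ of $X$ are chosen successively, each inside a suitable subspace of finite codimension depending on its predecessors, then their sum is direct and its coordinate projections have norm at most $4$. We then say that the $F_n$ are \emph{successive}. The passage to the infinite tree is made by Baudier's gluing \cite{Ba}.

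\begin{proof}[Proof of Theorem \ref{main}: equivalence of $i)$, $ii)$ and $iv)$]
Assume $i)$. There is $C$ such that, for every $n\ge0$ and every closed subspace $Y$ of finite codimension, there is $g_n:T_{2^{n+1}}\to Y$ which vanishes at the root, is $C$-Lipschitz for $\rho$, and satisfies
\begin{equation}\label{level}
\frac{\rho(s,t)}{12(n+1)^{1/q}}\le\|g_n(s)-g_n(t)\|\le\frac{C\rho(s,t)}{(n+1)^{1/q}}\qquad\text{when }|s|=|t|.
\end{equation}
If $X$ is super-reflexive, apply Proposition \ref{finite} with $H(t)=|t|$ and $U=\{-2,\dots,n\}$, and divide by $(n+1)^{1/q}$. The lower bound comes from the $j\in U$ with $\rho(s,t)/12<2^j\le\rho(s,t)/6$. If $X$ is not super-reflexive, neither is $Y$. We then divide Bourgain's embedding of $T_{2^{n+1}}$ into $Y$, normalized to be non-contracting, by $(n+1)^{1/q}$.

Choose a unit vector $e$ and maps $g_0,g_1,\dots$ so that $\R e$ and the spans of their ranges are successive. Let $f$ vanish at the root, and put
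$$f(t)=|t|\,e+\lambda g_n(t)+(1-\lambda)g_{n+1}(t),\qquad\lambda=\frac{2^{n+1}-|t|}{2^n},\qquad\text{if }2^n\le|t|\le2^{n+1}.$$
Since $\|g_n(t)\|\le C|t|$, the increment of $f$ along an edge has norm at most $1+5C$.

Suppose that $|s|=|t|=h\in[2^n,2^{n+1}]$. The weights are nonincreasing and $w_j\le w_h\sqrt{h/j}$ for $j\le h$. So the mean of any final segment of $w_1,\dots,w_h$ lies in $[w_h,2w_h]$, and
$$w_h\,\rho(s,t)\le\sigma_q(s,t)\le2w_h\,\rho(s,t),\qquad (n+2)^{-1/q}\le w_h\le(n+1)^{-1/q}.$$
One of $\lambda$ and $1-\lambda$ is at least $1/2$. Using \eqref{level} and the corresponding projection, we see that $\|f(s)-f(t)\|$ is comparable to $\sigma_q(s,t)$, with constants independent of $n$.

In general, let $\Delta=|t|-|s|\ge0$ and let $t'$ be the ancestor of $t$ at level $|s|$. Then
$$\sigma_q(s,t')+\Delta\le\sigma_q(s,t)\le\sigma_q(s,t')+2\Delta.$$
The triangle inequality shows that $f$ is Lipschitz for $\sigma_q$. Projecting onto $\R e$ gives $\Delta\le4\|f(s)-f(t)\|$, and therefore
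$$\|f(s)-f(t')\|\le\|f(s)-f(t)\|+(1+5C)\Delta\le(5+20C)\|f(s)-f(t)\|.$$
So both $\Delta$ and $\sigma_q(s,t')$ are bounded by a constant multiple of $\|f(s)-f(t)\|$. This proves $ii)$.

On $T_n$ we have $w_n\rho\le\sigma_q\le2\rho$, so $ii)$ implies $iv)$. Finally $iv)$ implies $i)$ by \eqref{lower}.
\end{proof}

\begin{cor}
For every infinite dimensional Banach space $X$,
$$\lim_{n\to\infty}\frac{\log c_X(T_n)}{\log\log n}=\frac1{q_X}.$$
\end{cor}

\begin{proof}
Use $iv)$ with $q=q_X$, and \eqref{lower} with every $r>q_X$.
\end{proof}

\section{Distortion of arbitrary trees}

We recall a definition from \cite{LNP}. Let $(S,d)$ be a finite rooted weighted tree and $0<\delta\le1$. A \emph{$\delta$-strong coloring} is a partition of the edges into paths, called classes, with two properties. Each class is contained in a path starting at the root. For all vertices $s,t$, at least half of the length of the path $[s,t]$ is covered by classes which meet it in length at least $\delta\,d(s,t)$. Let $\delta(S)$ be the largest $\delta$ for which such a coloring exists.

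Let $S_\R$ be the space obtained by replacing the edges of $S$ by intervals of the corresponding lengths. We write $\Pi_r(M)$ for the Markov $r$-convexity constant of a metric space $M$. We only need that $\Pi_r(M)\le c_Z(M)\Pi_r(Z)$ for every Banach space $Z$, together with the following results of \cite{LNP}.

\begin{thm}[Lee--Naor--Peres]\label{lnp}
Let $2\le r<\infty$. If a Banach space $Z$ has an equivalent $r$-convex norm, then $\Pi_r(Z)<\infty$. For every finite weighted tree $S$, the three quantities
$$c_{\ell_r}(S),\qquad\Pi_r(S_\R),\qquad\Big(\log\frac2{\delta(S)}\Big)^{1/r}$$
are equivalent, with constants depending only on $r$.
\end{thm}

\begin{proof}[End of the proof of Theorem \ref{main}]
We have $c_{\ell_q}(T_n)=O((\log n)^{1/q})$, by the previous section applied to $\ell_q$. So $iii)$ implies $iv)$. It remains to deduce $iii)$ from $i)$.

Every finite weighted tree embeds into $(T,\rho)$ with distortion at most $2$: replace its vertices by finite binary trees, and its edges by very long paths of nearly proportional lengths. So if $X$ is not super-reflexive, $iii)$ follows from Bourgain's theorem.

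Assume that $X$ is super-reflexive, and fix a $\delta$-strong coloring of $S$. Put $\Lambda=2/\delta$. By Theorem \ref{lnp}, it suffices to embed $S$ with distortion $O((\log\Lambda)^{1/q})$.

The \emph{age} of a point inside an edge of $S_\R$ is its distance to the first vertex of the class of that edge. For $i\in\Z$ and $t\in S$, let $H_i(t)$ be the length of the set of points between the root and $t$ whose age lies in $(\Lambda^{i-2},\Lambda^i]$. This is a height on $S$. Let
$$U_i=\{j\in\Z:\ \Lambda^{i-1}/48<2^j\le\Lambda^i/24\},$$
so that $|U_i|\le3\log_2\Lambda$. We keep only the finitely many $i$ for which $(\Lambda^{i-1},\Lambda^i]$ contains a distance between two vertices.

Proposition \ref{finite}, applied to $H_i$ and $U_i$, gives maps $g_i$. Take also a unit vector $e_P$ for each class $P$. We make these choices so that the lines $\R e_P$ and the spans of the ranges of the $g_i$ are successive. Let $L_P(t)$ be the length of the part of $P$ between the root and $t$, and define
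$$f(t)=\sum_PL_P(t)\,e_P+\sum_ig_i(t).$$
Each point is counted in at most two of the heights $H_i$. By Proposition \ref{finite} $a)$, applied to the edges, $f$ is Lipschitz with constant $1+2C(3\log_2\Lambda)^{1/q}$.

Let $s\ne t$ and $v=s\wedge t$. We may assume that $D=d(v,t)\ge d(s,t)/2$. Let $P$ be the class of the first edge of $[v,t]$. There are two cases.

\begin{enumerate}[1)]
\item $P$ covers a length at least $D/4$ of $[v,t]$.

The class $P$ contains no edge of $[v,s]$. So $L_P(t)-L_P(s)\ge D/4$, and $\|f(s)-f(t)\|\ge D/16$.

\item $P$ covers a length less than $D/4$ of $[v,t]$.

Then the other classes which meet $[v,t]$ in length at least $\delta D$ cover a total length at least $D/4$. Each of them meets $[v,t]$ in one of its own initial segments. On that segment the age is at most $D$, and on its second half the age exceeds $\delta D/2$. Choose $i$ with $\Lambda^{i-1}<D\le\Lambda^i$. Since $\delta D/2>\Lambda^{i-2}$, we get $H_i(t)-H_i(v)\ge D/8$. The integer $j$ with $D/48<2^j\le D/24$ belongs to $U_i$. By Proposition \ref{finite} $c)$, $\|g_i(s)-g_i(t)\|\ge D/48$, so $\|f(s)-f(t)\|\ge D/192$.
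\end{enumerate}
In both cases $\|f(s)-f(t)\|\ge d(s,t)/384$.
\end{proof}

\begin{cor}\label{law}
Let $X$ be an infinite dimensional Banach space with an equivalent $r$-convex norm. There is $C$ such that every finite weighted tree $S$ satisfies
$$C^{-1}c_{\ell_2}(S)^{2/r}\le c_X(S)\le C\,c_{\ell_2}(S)^{2/q_X}.$$
For every infinite dimensional Banach space $X$, we have $c_X(S)=c_{\ell_2}(S)^{2/q_X+o(1)}$ as $c_{\ell_2}(S)\to\infty$.
\end{cor}

\begin{proof}
The upper bound follows from Theorem \ref{main} $iii)$ and Theorem \ref{lnp}.

For the lower bound, let $f:S\to X$ satisfy $d(s,t)/K\le\|f(s)-f(t)\|\le d(s,t)$, and extend $f$ affinely to the edges. For $x\in S_\R$, let $\gamma(x)$ be the distance from $x$ to $S$. Define $\varphi:S_\R\to\ell_r$ by sending $x$ to $\gamma(x)$ times a unit basis vector attached to the edge of $x$. Both $f$ and $\varphi$ are $1$-Lipschitz. If $x,y$ lie on one edge, then $\|f(x)-f(y)\|\ge d(x,y)/K$. Otherwise, with $\gamma=\gamma(x)+\gamma(y)$,
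$$\|f(x)-f(y)\|\ge d(x,y)/K-2\gamma\qquad\text{and}\qquad\|\varphi(x)-\varphi(y)\|\ge\gamma/2.$$
So $(f,\varphi)$ embeds $S_\R$ into $X\oplus_\infty\ell_r$ with distortion at most $5K$. This space has an equivalent $r$-convex norm. By Theorem \ref{lnp}, $\Pi_r(S_\R)=O(K)$, and $\Pi_r(S_\R)$ is equivalent to $c_{\ell_2}(S)^{2/r}$.

The last assertion follows by letting $r$ decrease to $q_X$ if $q_X<\infty$, and from Theorem \ref{main} $iii)$ if $q_X=\infty$.
\end{proof}

\begin{cor}
For every infinite dimensional Banach space $X$, the supremum of $c_X(S)$ over the weighted trees with $n$ vertices is $(\log\log n)^{1/q_X+o(1)}$.
\end{cor}

\begin{proof}
For $X=\ell_2$ this supremum is of order $\sqrt{\log\log n}$, by \cite{B,Ma}. Apply Corollary \ref{law}.
\end{proof}

\begin{rk}
If the infimum defining $q_X$ is attained, then Corollary \ref{law} gives $c_X(S)$ up to a constant factor for every finite tree $S$. Our results do not decide whether it is attained. That finer property is characterized by Markov $q_X$-convexity \cite{LNP,MN}.
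\end{rk}

\end{document}
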